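\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\e}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ov}{\overline}
\newcommand{\He}{H_{\rm eff}}
\newcommand{\Hon}{H_{\rm on}}
\newcommand{\Fp}{\mathcal F_{\rm p}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\sx}{\mathsf x}
\newcommand{\sk}{\mathsf k}
\newcommand{\bpsi}{\boldsymbol\psi}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\re}{\operatorname{Re}}

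\begin{document}

\title{The Gross-Pitaevskii Equation for Condensates of\\ Quasi-particles in Gapped Quantum Spin Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Take a quantum spin system on $\bZ^3$ with a weak but fixed nearest neighbor coupling, for example the Ising model in a strong transverse field. Its ground state is in general entangled, and no conserved particle number is assumed. We excite a wave of amplitude $\e$ and wavelength $\e^{-1}$, containing of order $\e^{-1}$ quasi-particles, and follow it for times of order $\e^{-2}$. Under a non-resonance and a repulsivity condition, we prove that as $\e\to0$ the envelope of the wave solves the Gross-Pitaevskii equation. The coupling constant is given by the exact scattering length of two quasi-particles. The same conclusion holds for coherent initial data that are only required to satisfy bounds on the number and the kinetic energy of the quasi-particles.
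\end{abstract}

\section{Introduction}

The Gross-Pitaevskii (GP) equation
\begin{equation}\label{GP}
i\partial_t\ph_t=-D\Delta\ph_t+g|\ph_t|^2\ph_t,\qquad g=8\pi Da,
\end{equation}
is applied in physics to many condensates whose constituents do not appear in the Hamiltonian. Examples are magnons in magnetic insulators \cite{GRT}, the excess particles of a doped Mott insulator \cite{FWGF}, and the quanta of a massive real field \cite{BMZ}. The argument is always the same. A gapped system has a band of quasi-particles. Near the bottom of the band they should behave like bosons with dispersion $D|p|^2$. At low density they should interact only through their scattering length $a$, and processes that change their number should be too rare to matter.

For bosons that are present in the Hamiltonian from the start, \eqref{GP} was derived by Erd\H os, Schlein and Yau \cite{ESY}. Their key observation is that all powers of the energy are conserved, and that a bound on the second power forces the wave function to follow the zero energy scattering solution whenever two particles meet. This fixes the coupling constant in the BBGKY hierarchy, even for uncorrelated initial data, and the uniqueness theorem of \cite{ESY2} identifies the limit. For classical nonlinear fields and lattices, the cubic Schr\"odinger equation has been justified as an envelope equation \cite{KSM,GM}.

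We know of no derivation for an interacting quantum system in which the particles themselves are emergent. There are two obstacles. First, the vacuum is entangled, and neither the quasi-particles nor their interaction are explicit. Second, the number of quasi-particles need not be conserved. The condensate is then a highly excited state. Its rest energy exceeds the GP energy by a diverging factor, so conservation of energy alone says nothing on the GP scale.

In this paper we derive \eqref{GP} for a large class of quantum spin systems, at fixed spin and fixed small coupling. We first transform the Hamiltonian so that only collisions of many quasi-particles can change their number. Then we use the idea of \cite{ESY} twice, for the number conserving part. A second order energy estimate produces the scattering length. An estimate involving all powers of the energy shows that large clusters are too rare for the remaining terms to act.

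\section{The Main Results}\label{sec:main}

Each site of $\bZ^3$ carries a copy of $\mathbb C^{d+1}$, $d\ge1$, with basis $|0\ra,\dots,|d\ra$. We study the dynamics generated by
\begin{equation}\label{ham}
\Hon+\lambda V,\qquad \Hon=\sum_x\sum_{j=1}^dE_j\,|j\ra\la j|_x,\qquad V=\sum_{\la xy\ra}v_{xy}.
\end{equation}
Here $E_j>0$ and $E_1=1$, the last sum runs over nearest neighbor bonds, and $v$ is a Hermitian two-site matrix that is invariant under exchange of the sites. Define the real numbers
\[
\mu=-\la10|v|01\ra,\qquad J=\la11|v|11\ra-2\la10|v|10\ra+\la00|v|00\ra .
\]
We make two assumptions.
\begin{itemize}
\item[(A1)] \emph{Non-resonance.} No sum $\sum_{j\ge2}k_jE_j$ with integers $k_j\ge0$ is a positive integer.
\item[(A2)] \emph{Repulsivity.} $\mu>0$ and $J>-2\mu$.
\end{itemize}
Condition (A1) is empty for spin $1/2$, and it holds for almost all $E_2,\dots,E_d$. Condition (A2) is open, so $v$ need not have any internal symmetry. The Ising model in a transverse field has $d=1$, $v=-\sigma^1\otimes\sigma^1$, $\mu=1$ and $J=0$. Another example is the spin one magnet with on-site energy proportional to $(S^3)^2-bS^3$, $b\in(0,1)$ irrational, and $v=-S^1\otimes S^1-S^2\otimes S^2+JS^3\otimes S^3$, $J>-2$.

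For small $\lambda>0$ the infinite system has a unique ground state $\omega$ \cite{Y1}. Let $\Omega$ and $H\ge0$ be the vacuum vector and the Hamiltonian in its GNS representation. Fix $\delta\in(0,1/4)$ such that $1$ is the only number of the form $\sum_{j\ge1}k_jE_j$ in $[1-2\delta,1+2\delta]$. The spectrum of $H$ in $[1-\delta,1+\delta]$ is a single band
\[
m+\hat e(p),\qquad \hat e(p)=D|p|^2+O(|p|^4),\qquad m=1+O(\lambda),\quad D=\lambda\mu+O(\lambda^2)
\]
(see \cite{Y2}; this is also recovered below). Choose a Schwartz function $\eta$ such that $\int\eta(t)e^{itE}dt$ vanishes for $|E-1|\ge\delta$ and equals one for $|E-1|\le\delta/2$. The operator
\[
c_x^*=Z^{-1/2}\int dt\;\eta(t)\,e^{itH}\,|1\ra\la0|_x\,e^{-itH}
\]
is the usual Haag-Ruelle creation operator \cite{BDN}. The constant $Z>0$ is fixed by $\sum_x\la c_x^*\Omega,c_0^*\Omega\ra=1$. For a Schwartz function $\ph$ on $\bR^3$ we consider the coherent state
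\begin{equation}\label{coh}
\Psi_\e=\exp\Big(\e\sum_x\big[\ph(\e x)c_x^*-\ov{\ph(\e x)}c_x\big]\Big)\Omega .
\end{equation}
For a local self-adjoint observable $O$ with translates $O_x$, and a real Schwartz function $f$, put
\[
M_\e(f)=\e^2\sum_xf(\e x)\big(O_x-\omega(O)\big),\qquad F_O=\sum_x\la\Omega,O_xc_0^*\Omega\ra .
\]

\begin{theorem}\label{thm:1}
Assume (A1) and (A2), and let $\lambda>0$ be fixed and small enough. Let $g>0$ be given by the two-body problem \eqref{defg}, and let $\ph_t$ solve \eqref{GP} with $\ph_0=\ph$. Then, for all $t\in\bR$, $O$ and $f$, the observable
\begin{equation}\label{concl}
M_\e(f)-2\re\Big(F_O\,e^{-imt/\e^2}\int f\ph_t\Big)
\end{equation}
converges to zero in probability in the state $e^{-itH/\e^2}\Psi_\e$, as $\e\to0$. Moreover,
\begin{equation}\label{gexp}
g=\lambda\Big(\frac1{6(2\mu+J)}+\frac{\Gamma-1/6}{2\mu}\Big)^{-1}+O(\lambda^2),
\end{equation}
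where $\Gamma=0.2527\ldots$ is the Green function of the lattice Laplacian at the origin.
\end{theorem}

Thus $O_x-\omega(O)$ behaves on average like the classical wave $2\e\re(F_Oe^{-imt/\e^2}\ph_t(\e x))$. The state contains $N\approx\|\ph\|_2^2/\e$ quasi-particles in a region of diameter of order $N$, which is the GP scaling. The constants $m$, $D$ and $g$ are exact in $\lambda$. Already to first order, $g$ differs from the value $6\lambda(2\mu+J)$ that a product ansatz predicts. For the Ising model the two numbers are $7.91\ldots\lambda$ and $12\lambda$.

\medskip

To describe more general initial data we need the quasi-particle picture. A \emph{configuration} $A$ is a finite subset of $\bZ^3$ with a label $A_x\in\{1,\dots,d\}$ at each point. Set $a_A=\prod_{x\in A}|0\ra\la A_x|_x$ and $E(A)=\sum_{x\in A}E_{A_x}$. The configurations form an orthonormal basis of a Hilbert space $\cF$, on which $\cN$ counts the points. A configuration is \emph{pure} if all its labels are $1$. The pure ones span $\Fp\subset\cF$. We write $a_x=|0\ra\la1|_x$ and $n_x=a_x^*a_x$.

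The monomials $a_A^*a_B$ form a basis of the local operators. Let $w(S)$ be the least number of sites in a connected set containing $S$. For an operator $O=\sum O(A,B)a_A^*a_B$, and for a translation invariant formal sum $X=\sum X(A,B)a_A^*a_B$ without constant term (an \emph{interaction}), define
\[
|O|_\rho=\sum_{A,B}|O(A,B)|e^{\rho w(A\cup B\cup\{0\})},\qquad
\|X\|_\rho=\sum_{A\cup B\ni0}|X(A,B)|e^{\rho w(A\cup B)} .
\]

\begin{proposition}[Normal form]\label{prop:nf}
Fix an integer $n\ge2$. Call a monomial \emph{good} if $0<E(A)=E(B)\le n$, or if $E(A),E(B)>n$. For $0<\lambda\le\lambda_0(n)$ there are an automorphism $\alpha$ of the quasi-local algebra and a self-adjoint interaction $X$, both invariant under the lattice symmetries, with the following properties.
\begin{itemize}
\item[i)] All monomials of $X$ are good, and $\|X-\lambda\bar V\|_d\le C_n\lambda^2$, where $\bar V$ is the good part of $V$.
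\item[ii)] $|\alpha(O)-O|_d\le C_{n,O}\lambda$ for every local $O$.
\item[iii)] The ground state representation is given by $O\mapsto\alpha(O)$ on $\cF$. The vector $\Omega$ is the empty configuration, $H=\Hon+X$, and $\|X\Psi\|\le C_n\lambda\|\Hon\Psi\|$.
\end{itemize}
\end{proposition}

From now on we work on $\cF$, where $a_x$ annihilates a quasi-particle. Let $W$ be the part of $X$ with $E(A),E(B)>n$. By (A1), the rest of $X$ leaves $\Fp$ invariant. Hence
\begin{equation}\label{split}
H=m\cN+\He+W\ \text{ on }\Fp,\qquad \He=\sum_{1\le|A|=|B|\le n}h(A,B)\,a_A^*a_B ,
\end{equation}
with pure $A$ and $B$. We choose $m$ so that the one-body kernel $e(x-y)=h(\{x\},\{y\})$ has sum zero. This kernel is real and has cubic symmetry. By i),
\begin{equation}\label{first}
\He=\lambda\mu T+\lambda J\sum_{\la xy\ra}n_xn_y+H',\qquad T=\sum_{\la xy\ra}(a_x-a_y)^*(a_x-a_y),
\end{equation}
with $\|H'\|_d\le C_n\lambda^2$.

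The span $\cF_1$ of the vectors $a_x^*\Omega$ reduces $H$, which acts there as $m+\hat e(p)$. By the relative bound in iii), $H$ has no spectrum in $[1-\delta,1+\delta]$ on $\cF_1^\perp$. Therefore
\begin{equation}\label{cvac}
c_x\Omega=0,\qquad c_x^*\Omega=\sum_ys(y-x)a_y^*\Omega ,
\end{equation}
where $s$ is even, decays exponentially, and $|\sum s|=1$. Changing the phase of $|1\ra$ in $\cF$ does not affect $\He$, so we may assume $\sum s=1$. The integer $n$ is fixed after Proposition \ref{prop:cl}, depending only on $\mu$ and $J$.

For $\psi\in L^2(\bR^3)$, let $\psi^\e$ be obtained by restricting $\hat\psi$ to $[-\pi/\e,\pi/\e]^3$, and set
\[
\beta(\psi)=\e^2\sum_x\ov{\psi^\e(\e x)}\,a_x .
\]

\begin{theorem}\label{thm:2}
Let the model be as in Theorem \ref{thm:1}. Suppose that the normalized vectors $\Psi_\e\in\Fp$ have at most $C/\e$ particles, that $\la\Psi_\e,T\Psi_\e\ra\le C\e$, and that for some $\ph\in H^1(\bR^3)$
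\begin{equation}\label{eig}
\big\|\big(\beta(\psi)-\la\psi,\ph\ra\big)\Psi_\e\big\|\to0\qquad\text{for all }\psi\in L^2(\bR^3).
\end{equation}
Then \eqref{concl} converges to zero in probability in the state $e^{-itH/\e^2}\Psi_\e$, for all $t$, $O$ and $f$.
\end{theorem}

As in \cite{ESY}, we assume neither a correlation structure nor convergence of the energy to its GP value. We do not obtain a rate, and we do not treat couplings $\lambda$ outside the perturbative range.

\medskip

After \cite{ESY}, other derivations of \eqref{GP} were found in \cite{Pi,BS}. The theory has recently been extended to three-body forces \cite{TV} and to almost-bosonic anyons \cite{An}. All these works start from a conserved number of particles over an empty vacuum. For bound fermion pairs, \cite{HS} starts from the BCS approximation. Classical dynamics was derived from spin systems in \cite{FKL} in the limit of large spin or long range.

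At fixed spin and range, the results on quasi-particles that we know concern a fixed number of them: bands and scattering states were constructed in \cite{Y2,BDN}. In continuum field theory, Dimock \cite{Di} treated the nonrelativistic limit of two particles. The prethermalization theorem of \cite{ADHH} gives an approximately conserved number for times nearly exponential in $1/\lambda$. At fixed $\lambda$ these times are bounded, whereas ours diverge.

The proof of Proposition \ref{prop:nf} adapts the iterations of \cite{ADHH} and \cite{DS}. The latter decouples the ground state, and we decouple all sectors up to energy $n$. Formal expansions of this kind are standard in physics \cite{KU}.

\section{The Equation of Motion and the Scattering Length}\label{sec:eom}

The identity $a_x^2=0$ gives $a_xa_y=a_x(a_y-a_x)$. So two quasi-particles cannot be close without paying kinetic energy. Write $|x|$ for the $\ell^1$ norm on $\bZ^3$, $\la x\ra=1+|x|$, and $\mu_*=\min(\mu,\mu+J/2)>0$.

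\begin{lemma}\label{lm:basic}
Let $\Psi\in\Fp$ be in the domain of $\cN$, and let $|B|\ge2$. Then
\begin{gather}
\sum_x\|(a_{x+r}-a_x)\Psi\|^2\le|r|^2\|T^{1/2}\Psi\|^2,\qquad \sum_x\|a_{B+x}\Psi\|^2\le w(B)^2\|T^{1/2}\Psi\|^2,\label{null}\\
\sum_y\frac{\|a_y\Psi\|^2}{\la y-x\ra^2}+\Big(\sum_y\|a_y\Psi\|^6\Big)^{1/3}\le C_0\|T^{1/2}\Psi\|^2,\label{hardy}
\end{gather}
with a universal $C_0$. For $\lambda\le\lambda_0(n)$ we have
\begin{equation}\label{coer}
\tfrac12\lambda\mu_*T\le\He\le C_n\lambda T .
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows by telescoping along a path, and the second from the identity above. The bound \eqref{hardy} combines the discrete Hardy and Sobolev inequalities for $y\mapsto\|a_y\Psi\|$.

On each bond, $0\le2n_xn_y\le(a_x-a_y)^*(a_x-a_y)$. Hence the first two terms of \eqref{first} add up to at least $\lambda\mu_*T$. The one-body kernel $e'$ of $H'$ is even and has sum zero, so the one-body part of $H'$ is $-\frac12\sum e'(x-y)(a_x-a_y)^*(a_x-a_y)$. Now \eqref{null} gives $\pm H'\le C_n\lambda^2T$.
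\end{proof}

If $A\ne\emptyset$ and $\Psi\in\cF$ has at most $N$ particles, duality and the Schwarz inequality give
\begin{equation}\label{dual}
\Big\|\sum_xf_x\,a_{A+x}^*a_{B+x}\Psi\Big\|\le\|f\|_\infty(N+|A|)^{1/2}\Big(\sum_x\|a_{B+x}\Psi\|^2\Big)^{1/2}.
\end{equation}
On $\Fp$ we have
\begin{equation}\label{comm}
[a_y,a_A^*a_B]={\bf 1}(y\in A)\,a^*_{A\setminus y}(1-2n_y)a_B .
\end{equation}
The equation of motion is therefore
\begin{equation}\label{eom}
[a_x,\He]=(e*a)_x+R_x,\qquad R_x=\sum_{|B|=|A|+1\ge2}r(A,B)\,a_{A+x}^*a_{B+x},
\end{equation}
with $|R_0|_d<\infty$. The terms of $R_0$ with $|A|=1$ are
\begin{equation}\label{cubic}
-2\sum_ye(y)\,a_0^*a_0a_y+\sum_{y\ne0}\sum_{|B|=2}h(\{0,y\},B)\,a_y^*a_B .
\end{equation}
Replacing each $a_x$ by a slowly varying number here would give the wrong constant, because the product of two annihilators has structure on the lattice scale.

This structure is described by the two-body problem. Let $\cV$ be the space of even functions $u$ on $\bZ^3$ with $u(0)=0$ and $\nabla u\in\ell^2$. Each $u\in\cV$ has a limit at infinity, and $\|u-u(\infty)\|_6\le C\|\nabla u\|_2$. The finitely supported elements are dense in $\cV_0=\{u\in\cV:u(\infty)=0\}$. Write $u(\{y,z\})=u(y-z)$. On two-particle functions of total momentum zero, $\He$ acts as
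\[
(\mathfrak hu)(r)=2(e*u)(r)+\sum_{|B|=2}h(\{0,r\},B)\,u(B),\qquad r\ne0 .
\]
The associated Hermitian form on $\cV$ is
\[
\cE(u,u')=-\sum_{r,r'}e(r-r')\,\ov{(u(r)-u(r'))}\,(u'(r)-u'(r'))+\sum_{r\ne0}\sum_{|B|=2}\ov{u(r)}\,h(\{0,r\},B)\,u'(B).
\]
We define the scattering length $a$ by the usual variational principle,
\begin{equation}\label{defg}
g=8\pi Da=\inf\{\cE(u,u):u\in\cV,\ u(\infty)=1\}.
\end{equation}
Let $u_0(r)={\bf 1}(r\neq0)$.

\begin{lemma}\label{lm:two}
We have $g>0$, and \eqref{gexp} holds. If $u\in\cV$ and $\mathfrak hu=0$, then $\cE(u_0,u)=g\,u(\infty)$.
\end{lemma}

\begin{proof}
Since $|u(r)|\le|r|\,\|\nabla u\|_2$, formula \eqref{first} gives
\[
\cE(u,u)=2\lambda\mu\|\nabla u\|_2^2+\lambda J\sum_{|r|=1}|u(r)|^2+O(\lambda^2)\|\nabla u\|_2^2 .
\]
The sum over $|r|=1$ is at most $\|\nabla u\|_2^2$. By (A2), $\cE$ is thus a scalar product equivalent to the Dirichlet one. The functional $u\mapsto u(\infty)$ is continuous, so $g>0$, and the minimizer $u_*$ spans the $\cE$-orthogonal complement of $\cV_0$. If $\mathfrak hu=0$, then $u$ lies in this complement, so $u=u(\infty)u_*$. Since $u_0-u_*\in\cV_0$, we get $\cE(u_0,u_*)=g$.

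The minimizer of the leading form takes one value $b$ on the six neighbors of the origin. The set $\{|r|\le1\}$ has capacity $(\Gamma-1/6)^{-1}$. Minimizing $6(2\mu+J)b^2+2\mu(1-b)^2/(\Gamma-1/6)$ over $b$ gives \eqref{gexp}.
\end{proof}

Our two main estimates hold on the low energy space
\[
\cL_\Lambda=\operatorname{Ran}\,{\bf 1}(\cN\le\Lambda/\e)\,{\bf 1}(\He\le\Lambda\e)\subset\Fp .
\]
Fix a radial $\chi\in C_0^\infty(\bR^3)$ that equals one for $|p|\le1$ and zero for $|p|\ge2$. For $0<\kappa\le1$, let $a^\kappa_x$ be the result of applying the Fourier multiplier $\chi(p/\kappa)$ to $x\mapsto a_x$.

\begin{proposition}[Second order energy estimate]\label{prop:H2}
For normalized $\Psi\in\cL_\Lambda$,
\[
\sum_{i=1}^3\sum_x\big\|\He^{1/2}(\nabla_ia^\kappa)_x\Psi\big\|^2\le C(\e^2+\kappa^3\e).
\]
\end{proposition}

By \eqref{coer}, this bounds a mixed derivative in the positions of two particles, as does Proposition 3.1 of \cite{ESY}. There the short scale structure is divided out. Here it is cut off at distance $1/\kappa$, and it accounts for the term $\kappa^3\e$.

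\begin{proposition}[Higher order energy estimate]\label{prop:cl}
There is $\nu\in(0,1]$, depending only on $\mu$ and $J$, such that the following holds for all $n\ge2$ and $\lambda\le\lambda_0(n)$. If $\Psi\in\cL_\Lambda$ is normalized and $|B|\ge n$, then
\begin{equation}\label{cluster}
\sum_x\|a_{B+x}\Psi\|^2\le Cw(B)^{2n}\e^{\nu n-5/2},\qquad \|W\Psi\|\le C\e^{\nu n/2-2}.
\end{equation}
\end{proposition}

We fix $n\ge10/\nu$, so that $\|W\Psi\|\le C\e^3$. With larger $n$, and correspondingly smaller $\lambda$, the number of quasi-particles is conserved up to any prescribed power of $1/\e$ in time.

\medskip

\emph{Notation.} Constants $C_n$ do not depend on $\lambda$. Constants $C$ may depend on the model, on $\lambda$, on $\Lambda$ and on test functions, but not on $\e$, $\kappa$ or the length $\ell$ used below. The parameter $\e$ is always small. We write $\cD$ for the functions on $\bR^3$ with Fourier transform in $C_0^\infty$, and we set $S=(1-\Delta)^{1/2}$ and $K=1+\He/\e$.

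\section{Proof of Theorem \ref{thm:1} and Theorem \ref{thm:2}}\label{sec:proof}

We give the argument here and prove the statements it uses in the following sections.

\begin{proof}[Proof of Theorem \ref{thm:2}]
\emph{Step 1. Regularization.} Let $\vartheta\in C_0^\infty(\bR)$ satisfy $0\le\vartheta\le1$, $\vartheta=1$ on $[0,1/2]$ and $\vartheta=0$ on $[1,\infty)$. For large $\Lambda$, let $\Phi$ be the normalization of $\vartheta(K/\Lambda)\Psi_\e$. Then $\Phi\in\cL_\Lambda$, and by \eqref{coer}
\[
\|\Phi-\Psi_\e\|\le C_1\Lambda^{-1/2},
\]
with $C_1$ independent of $\Lambda$. By Lemma \ref{lm:beta} i) and iii), $\Phi$ still satisfies \eqref{eig}. Put $\Phi_t=e^{-it\He/\e^2}\Phi\in\cL_\Lambda$. Duhamel's formula, \eqref{split} and Proposition \ref{prop:cl} give
\begin{equation}\label{norm}
\big\|e^{-itH/\e^2}\Psi_\e-e^{-imt\cN/\e^2}\Phi_t\big\|\le C_1\Lambda^{-1/2}+C|t|\e .
\end{equation}

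\emph{Step 2. The infinite hierarchy.} For $\bpsi=\psi_1\otimes\dots\otimes\psi_k$ write $\beta(\bpsi)=\prod_j\beta(\psi_j)$. Define the marginal densities on $L^2(\bR^{3k})$ by
\[
\la\bpsi,\gamma^{(k)}_{\e,t}\bpsi'\ra=\la\beta(\bpsi')\Phi_t,\beta(\bpsi)\Phi_t\ra .
\]
By Theorem \ref{thm:comp} they are compact, and their limit points satisfy
\begin{equation}\label{apriori}
\tr S_1^2\cdots S_k^2\,\gamma_t^{(k)}\le C^k .
\end{equation}
By Theorem \ref{thm:conv}, the limit points solve
\begin{equation}\label{hier}
\gamma_t^{(k)}=\mathcal U_t\gamma_0^{(k)}-ig\sum_{j=1}^k\int_0^tds\;\mathcal U_{t-s}\tr_{k+1}\big[\delta(\sx_j-\sx_{k+1}),\gamma_s^{(k+1)}\big],
\end{equation}
where $\mathcal U_t$ is conjugation by $e^{itD\sum_j\Delta_j}$. By \eqref{eig}, $\gamma_0^{(k)}=|\ph\ra\la\ph|^{\otimes k}$.

\medskip

\emph{Step 3. Uniqueness.} We use the following result, after rescaling time by $D$.

\begin{theorem}[{\cite[Theorem 9.1]{ESY2}, \cite[Theorem 4.1]{ESY}}]
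On a bounded time interval and for given initial data, \eqref{hier} has at most one weak* continuous solution consisting of non-negative, permutation symmetric trace class operators that satisfy \eqref{apriori} for all $k$ and $t$.
\end{theorem}

Since $g>0$, the solution $\ph_t$ of \eqref{GP} is global and bounded in $H^1$, and $|\ph_t\ra\la\ph_t|^{\otimes k}$ solves \eqref{hier}. Hence $\gamma_{\e,t}^{(k)}\to|\ph_t\ra\la\ph_t|^{\otimes k}$ in the weak* sense.

\medskip

\emph{Step 4. The phase.} By \eqref{motion} below, the functions $t\mapsto\la\Phi_t,\beta(\psi)\Phi_t\ra$ are equicontinuous. Along a subsequence they converge to $\la\psi,\phi_t\ra$, for some $\phi_t\in L^2$. The Schwarz inequality gives $|\la\psi,\phi_t\ra|\le|\la\psi,\ph_t\ra|$ for all $\psi$, so $\phi_t=z(t)\ph_t$.

Step 3 for $k=1,2$, together with $\|[\beta(\psi),\beta(\psi)^*]\|\le\e\|\psi\|_2^2$, shows that
\[
\big\|\big(\beta(\psi_2)^*\beta(\psi_1)-\la\ph_t,\psi_2\ra\la\psi_1,\ph_t\ra\big)\Phi_t\big\|\to0 .
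\]
Consequently
\[
\la\beta(\psi_1)\Phi_t,\beta(\psi_2)\beta(\psi_3)\Phi_t\ra\to\la\ph_t,\psi_1\ra\la\psi_2,\ph_t\ra\la\psi_3,\phi_t\ra .
\]
Take the scalar product of \eqref{motion}, for $k=1$, with $\Phi_t$, and apply Proposition \ref{prop:repl}. Letting $\e\to0$ and then $\ell\to0$, we find $i\partial_t\phi_t=-D\Delta\phi_t+g|\ph_t|^2\phi_t$, tested against $\cD$. Comparison with \eqref{GP} shows that $z$ is constant, unless $\ph=0$. Since $\phi_0=\ph$, in both cases $\phi_t=\ph_t$. Expanding the square, we conclude that
\begin{equation}\label{eigt}
\big\|\big(\beta(\psi)-\la\psi,\ph_t\ra\big)\Phi_t\big\|\to0 .
\end{equation}

\emph{Step 5. Conclusion.} By the commutator bound just used, \eqref{eigt} also holds for the adjoint operator. Moreover, $\beta(\psi)e^{-is\cN}=e^{-is}e^{-is\cN}\beta(\psi)$. By Lemma \ref{lm:obs}, the operator \eqref{concl} applied to $e^{-imt\cN/\e^2}\Phi_t$ therefore tends to zero in norm. By \eqref{norm}, the probability in the state $e^{-itH/\e^2}\Psi_\e$ that \eqref{concl} exceeds a given positive number in absolute value is at most $C_1^2/\Lambda$ in the limit. Now let $\Lambda\to\infty$.
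\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}]
By Lemma \ref{lm:coh}, the states \eqref{coh} differ by $o(1)$ in norm from states satisfying the hypotheses of Theorem \ref{thm:2}. Such a difference does not affect convergence in probability. The claims about $g$ are contained in Lemma \ref{lm:two}.
\end{proof}

\section{Energy Estimates}

\subsection{The Second Order Estimate}

We say that a multiplier has \emph{order $s$} if it is of the form $\kappa^s\psi_\kappa(p/\kappa)$, where $\psi_\kappa$ is supported in $|p|\le2$ and each of its derivatives is bounded uniformly in $\kappa$. Its kernel satisfies $\|\sk\|_q\le C\kappa^{s+3-3/q}$. For any family of vectors $\xi_z$, the Schwarz and H\"older inequalities, \eqref{hardy} and \eqref{coer} give
\begin{equation}\label{sob}
\sum_x\|a_{x+y}(\sk*\xi)_x\|^2\le\|\sk\|_1\sum_{z,x}|\sk(x-z)|\,\|a_{x+y}\xi_z\|^2\le C\kappa^{2s+1}\sum_z\|\He^{1/2}\xi_z\|^2 ,
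\end{equation}
uniformly in $y$. By averaging over $y$, the same bound holds with $a_x^{\kappa'}$ in place of $a_{x+y}$, for any $\kappa'$.

\begin{proof}[Proof of Proposition \ref{prop:H2}]
Fix $i$, and let $Q$ be the multiplier $\nabla_i\chi(p/\kappa)$, which has order one. Put $\xi_x=(Qa)_x\Psi$ and $\mathcal X=\sum_x\la\xi_x,\He\xi_x\ra$. This sum is finite because $\He\le C\cN$. By \eqref{eom},
\[
\mathcal X=\sum_x\la\xi_x,(Qa)_x\He\Psi\ra-\sum_x\la\xi_x,(e*\xi)_x\ra-\sum_x\la(Q^*\xi)_x,R_x\Psi\ra .
\]
The first sum is bounded by $C\|T^{1/2}\Psi\|\,\|T^{1/2}\He\Psi\|\le C\e^2$. The second sum is non-negative, since $\hat e\ge0$ by \eqref{coer}.

Every monomial of $R_x$ has at least one creator and at least two annihilators. We move the creators to the left and keep one of them. By \eqref{sob} with $s=1$ and by \eqref{null}, the third sum is then bounded by $C(\kappa^3\mathcal X)^{1/2}\e^{1/2}$. Hence $\mathcal X\le C\e^2+C(\kappa^3\e\mathcal X)^{1/2}$, which proves the claim.
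\end{proof}

\begin{corollary}\label{cor:dyadic}
For normalized $\Psi\in\cL_\Lambda$ and $\kappa/2\le\kappa'\le\kappa\le1/2$,
\[
\sum_x\big\|\big((a_x^\kappa)^2-(a_x^{\kappa'})^2\big)\Psi\big\|^2\le C(\e^2/\kappa+\kappa^2\e).
\]
\end{corollary}

\begin{proof}
The operator equals $(a_x^\kappa+a_x^{\kappa'})(a_x^\kappa-a_x^{\kappa'})$. The multiplier in the second factor is supported in $\kappa/2\le|p|\le2\kappa$. So this factor is $\sum_i\sk_i*\nabla_ia^{2\kappa}$, with $\sk_i$ of order $-1$. Apply \eqref{sob} and Proposition \ref{prop:H2}.
\end{proof}

\subsection{The Higher Order Estimate}

We use a weight in the manner of Agmon \cite{Ag}. It is a power of the distance, so that Hardy's inequality can take the place of a spectral gap. All powers of $\He$ enter through a supremum over the invariant space $\cL_\Lambda$.

\begin{proof}[Proof of Proposition \ref{prop:cl}]
For $L\ge1$ define
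\[
\theta_x(y)=\max\Big(1,\frac L{\la y-x\ra}\Big)^\nu,\qquad \Theta_x=\prod_y\theta_x(y)^{n_y},\qquad \Xi_x=\Theta_x-1,
\]
and
\[
\mathcal M=\sup\Big\{\sum_x\|\Xi_x\Psi\|^2:\Psi\in\cL_\Lambda,\ \|\Psi\|=1\Big\}.
\]
The operator $\Xi_x$ is bounded, and it vanishes unless some $y$ with $\la y-x\ra<L$ is occupied. Hence $\mathcal M<\infty$, and by \eqref{hardy}
\begin{equation}\label{ag1}
\|\Xi_x\Psi\|^2\le C_0L^2\|T^{1/2}\Xi_x\Psi\|^2 .
\end{equation}

Put $\tau_x(A,B)=\sum_{y\in A}\log\theta_x(y)-\sum_{y\in B}\log\theta_x(y)$. Then
\[
[\Xi_x,[\Xi_x,a_A^*a_B]]=2(\cosh\tau_x-1)\,\Theta_xa_A^*a_B\Theta_x .
\]
The identity $\Xi\He\Xi=\frac12(\Xi^2\He+\He\Xi^2)-\frac12[\Xi,[\Xi,\He]]$ thus implies
\begin{equation}\label{ag2}
\|\He^{1/2}\Xi_x\Psi\|^2\le\re\la\Xi_x\Psi,\Xi_x\He\Psi\ra+\sum_yU_x(y)\|a_y\Theta_x\Psi\|^2,
\end{equation}
where $U_x(y)=\sum_{A\cup B\ni y}|h(A,B)|(\cosh\tau_x(A,B)-1)$.

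Let $y\in A\cup B$ and $w=w(A\cup B)$. Matching the points of $A$ with those of $B$, we find
\[
|\tau_x|\le\nu|A|\min\Big(\log(1+w),\frac{w(1+w)}{\la y-x\ra}\Big).
\]
Also, $\tau_x=0$ unless $\la y-x\ra\le L+w$. Now use $\cosh\tau-1\le\tau^2e^{|\tau|}$, $|A|\le n$ and \eqref{first}. This gives
\[
U_x(y)\le\frac{C_2\lambda\mu\nu^2+C_n\lambda^2}{\la y-x\ra^2},\qquad \sum_xU_x(y)\le CL,
\]
where $C_2$ is universal. Choose $\nu$ with $C_2\mu\nu^2\le\mu_*/(16C_0)$. This choice does not depend on $n$. For $\lambda\le\lambda_0(n)$ we then have $U_x(y)\le\lambda\mu_*/(8C_0\la y-x\ra^2)$.

Since $\Theta_x=\Xi_x+1$, it follows from \eqref{hardy} and \eqref{coer} that the last term of \eqref{ag2} is at most
\[
\tfrac12\|\He^{1/2}\Xi_x\Psi\|^2+2\sum_yU_x(y)\|a_y\Psi\|^2 .
\]
We sum over $x$. Because $\He\Psi\in\cL_\Lambda$ and $\|\He\Psi\|\le\Lambda\e$, we obtain
\[
\sum_x\|\He^{1/2}\Xi_x\Psi\|^2\le2\Lambda\e\mathcal M+CL/\e .
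\]
With \eqref{ag1}, this gives $\mathcal M\le CL^2\e\mathcal M+CL^3/\e$. Taking $L$ to be a small multiple of $\e^{-1/2}$, we conclude that $\mathcal M\le C\e^{-5/2}$.

Let $|B|\ge n$. We may assume that $B$ is pure and contains $0$. On configurations containing $B+x$ we have $\Theta_x\ge(L/w(B))^{\nu n}$. Therefore
\[
\|a_{B+x}\Psi\|\le(w(B)/L)^{\nu n}\big(\|\Xi_x\Psi\|+\|a_x\Psi\|\big),
\]
and the first bound in \eqref{cluster} follows. Only the monomials of $W$ with pure $B$ act on $\Psi$, and these have $|B|>n$ and $A\neq\emptyset$. So the second bound follows from the first, \eqref{dual} and $\|W\|_d<\infty$.
\end{proof}

\section{Compactness of the Marginal Densities}

For $\psi\in\cD$ put $R(\psi)=\sum_x\ov{\psi(\e x)}R_x$. By \eqref{eom},
\begin{equation}\label{betaH}
\e^{-2}[\beta(\psi),\He]=\beta\big(\e^{-2}\hat e(\e p)\psi\big)+R(\psi).
\end{equation}

\begin{lemma}\label{lm:beta}
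Let $\Psi\in\Fp$ have at most $\Lambda/\e$ particles, and let $\psi,\psi'\in\cD$.
\begin{itemize}
\item[i)] For orthonormal $\psi_i$ in $L^2$, respectively in $\cD$,
\[
\sum_i\|\beta(\psi_i)\Psi\|^2\le\Lambda\|\Psi\|^2,\qquad \sum_i\|\beta(S\psi_i)\Psi\|^2\le C\|K^{1/2}\Psi\|^2 ,
\]
with $C$ independent of the family. Moreover, $\|[\beta(\psi),\beta(\psi)^*]\|\le\e\|\psi\|_2^2$.
\item[ii)] $\|R(\psi)\Psi\|\le C\|K^{1/2}\Psi\|$ and $\|[\beta(\psi'),R(\psi)]\Psi\|\le C\e\|K^{1/2}\Psi\|$.
\item[iii)] For $\vartheta\in C_0^\infty(\bR)$, $\|[\beta(\psi),\vartheta(K)]\Psi\|\le C\e\|K^{1/2}\Psi\|$.
\item[iv)] If $\Psi\in\cL_\Lambda$ is normalized, $\psi_1,\dots,\psi_k\in\cD$ and $\xi=\beta(\bpsi)\Psi$, then there is $\xi'\in\cL_{\Lambda+1}$ with $\|K^{1/2}(\xi-\xi')\|\le C\e^{1/2}$.
\end{itemize}
\end{lemma}

\begin{proof}
The map $\psi\mapsto\e^{3/2}\psi^\e(\e\,\cdot)$ is a partial isometry from $L^2$ to $\ell^2$. By Bessel's inequality, the two sums in i) are bounded by the expectations of $\e\cN$ and of $\e\cN+C\e^{-1}T$. The commutator bound follows from $[a_x,a_y^*]=\delta_{xy}(1-2n_x)$.

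The first bound in ii) follows from \eqref{dual} and \eqref{null}. By \eqref{comm}, the left side of the second is at most
\[
C\e^2\sum_{A,B}|r(A,B)|\,|A|\sum_x|\psi(\e x)|\,\|a_{B+x}\Psi\|\le C\e^{1/2}\|T^{1/2}\Psi\| .
\]

By \eqref{betaH}, we now have $\|[\beta(\psi),K]\Psi\|\le C\e\|K^{1/2}\Psi\|$. Duhamel's formula gives the same bound for $[\beta(\psi),e^{isK}]$, with an extra factor $|s|$. Part iii) follows by Fourier transformation. We also get $\|K\beta(\psi)\Psi\|\le C\|K\Psi\|$.

For iv), take $\xi'=\vartheta(K)\xi$, with $\vartheta=1$ on $[1,\Lambda+1]$ and $\vartheta=0$ on $[\Lambda+2,\infty)$. Then $\|\xi-\xi'\|\le C\e$ by iii), while $\|K(\xi-\xi')\|\le C$. Interpolate between the two bounds.
\end{proof}

The operators $\beta(\psi)$ commute with each other. By \eqref{betaH} and the lemma, for $\psi_j\in\cD$,
\begin{equation}\label{motion}
\big(i\partial_t-\e^{-2}\He\big)\beta(\bpsi)\Phi_t=\sum_{j=1}^k\big[\beta(-D\Delta\psi_j)+R(\psi_j)\big]\prod_{i\ne j}\beta(\psi_i)\Phi_t+o(1).
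\end{equation}
The error is small in norm and the right side is bounded, both uniformly in $t$. In the time derivative of a scalar product of two such vectors, the terms $\e^{-2}\He$ cancel.

\begin{theorem}\label{thm:comp}
Every sequence $\e\to0$ has a subsequence along which all $\gamma_{\e,t}^{(k)}$ converge in the weak* sense, locally uniformly in $t$. The limits are weak* continuous, non-negative and symmetric, and they satisfy \eqref{apriori}.
\end{theorem}

\begin{proof}
The operators $\gamma_{\e,t}^{(k)}$ are non-negative and symmetric, with trace at most $\Lambda^k$. By \eqref{motion}, their matrix elements between products of functions in $\cD$ are equicontinuous. The Arzel\`a-Ascoli theorem and a diagonal argument give the subsequence.

Let $(\psi_i)$ be a finite orthonormal family in $\cD$, and let $\xi$ be a product of operators $\beta(S\psi_i)$ applied to $\Phi_t$. By parts i) and iv) of Lemma \ref{lm:beta},
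\[
\sum_i\|\beta(S\psi_i)\xi\|^2\le C\|K^{1/2}\xi\|^2\le C(\Lambda+2)\|\xi\|^2+o(1).
\]
The constant depends neither on the family nor on the number of factors. Iterate $k$ times and let $\e\to0$. Since $\cD$ is a core for $S$, the supremum over all families gives \eqref{apriori}.
\end{proof}

\section{Convergence to the Infinite Hierarchy}

For $\ell>0$ and $\sx\in\bR^3$, let $\chi_{\ell,\sx}\in\cD$ be the function defined by $\la\chi_{\ell,\sx},\psi\ra=(\chi(\ell p)\psi)(\sx)$. The scattering length appears in the next proposition.

\begin{proposition}\label{prop:repl}
Let $\psi\in\cD$, and let $\Psi,\Psi'\in\cL_\Lambda$ be bounded families of vectors depending on $\e$. For all small $\ell$,
\[
\limsup_{\e\to0}\Big|\la\Psi',R(\psi)\Psi\ra-g\int d\sx\;\ov{\psi(\sx)}\,\big\la\beta(\chi_{\ell/8,\sx})\Psi',\beta(\chi_{\ell,\sx})^2\Psi\big\ra\Big|\le C\ell^{1/2}.
\]
\end{proposition}

\begin{proof}
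We work along a sequence that realizes the upper limit. Say that a family $(\xi_x)$ has \emph{size} $\e^s$ if $(\sum_x\|\xi_x\|^2)^{1/2}\le C\e^s$. The family $a_x\Psi$ has size $\e^{-1/2}$. By \eqref{null} and \eqref{eom}, the families
\begin{equation}\label{sizes}
(a_{x+r}-a_x)\Psi,\qquad a_{B+x}\Psi\ \ (|B|\ge2),\qquad \He a_x\Psi
\end{equation}
have size $\e^{1/2}$, and likewise for $\Psi'$. The constants grow at most linearly in $|r|$ and $w(B)$. This justifies dominated convergence in all the sums below.

\medskip

\emph{Step 1. The limiting pair function.} The numbers
\[
u_\e(y';y,z)=\sum_x\ov{\psi(\e x)}\,\la a_{x+y'}\Psi',a_{x+y}a_{x+z}\Psi\ra
\]
are bounded by $C|y-z|$. After passing to a subsequence, they all converge. By \eqref{sizes}, changing $y'$ alters $u_\e$ by $O(\e)$. So does a common translation of $y'$, $y$ and $z$, because $\psi(\e x)$ has gradient $O(\e)$. The limit is therefore of the form $u(y-z)$, where $u$ is even and $u(0)=0$.

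We claim that $u\in\cV$. Let $b$ be finitely supported, and let $z$ be a unit vector. Then
\[
\Big|\sum_y\ov{b(y)}\big(u_\e(0;y,z)-u_\e(0;y,0)\big)\Big|\le C\e^{1/2}\Big(\sum_x\Big\|\sum_yb(y)a_{x+y}^*a_x\Psi'\Big\|^2\Big)^{1/2}.
\]
Since $[a_y,a_y^*]\le1$, the sum on the right is at most $C\|b\|_2^2/\e+C_b\e$, where only $C_b$ depends on $b$. In the limit we get the bound $C\|b\|_2$. Hence $\nabla u\in\ell^2$.

\medskip

\emph{Step 2. The zero energy equation.} For $y\ne z$ consider
\[
\sum_x\ov{\psi(\e x)}\,\la a_x\Psi',[a_{x+y}a_{x+z},\He]\Psi\ra .
\]
Each of the two terms of the commutator contributes $O(\e)$. For the first we use $\|\He\Psi\|\le C\e$ and $\He\Psi\in\cL_\Lambda$, and for the second we use \eqref{sizes}.

On the other hand, we can expand $[a_ya_z,\He]$ in monomials, which have $|B|=|A|+2$. If $A\ne\emptyset$, moving $a^*_{A+x}$ to the left produces two families of size $\e^{1/2}$, so these terms contribute $O(\e)$. The terms with $A=\emptyset$ are
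\[
\sum_{|B|=2}\la\Omega,a_ya_z\He a_B^*\Omega\ra\,a_B ,
\]
and their contribution tends to $(\mathfrak hu)(y-z)$. Thus $\mathfrak hu=0$.

In the same way, the terms of $R(\psi)$ with $|A|\ge2$ contribute $O(\e)$ to $\la\Psi',R(\psi)\Psi\ra$. By \eqref{cubic} and Lemma \ref{lm:two},
\begin{equation}\label{limR}
\la\Psi',R(\psi)\Psi\ra\to-2(e*u)(0)+\sum_{y\ne0}\sum_{|B|=2}h(\{0,y\},B)u(B)=\cE(u_0,u)=g\,u(\infty).
\end{equation}

\emph{Step 3. From the lattice scale to the macroscopic scale.} Let
\[
I_\kappa=\sum_x\ov{\psi(\e x)}\,\la a_x\Psi',(a_x^\kappa)^2\Psi\ra .
\]
For fixed $\kappa$, it converges to $\sum_r(\sk*\sk)(r)u(r)$, where $\sk$ is the kernel of $\chi(p/\kappa)$. This limit differs from $u(\infty)$ by at most
\[
\|\sk*\sk\|_{6/5}\,\|u-u(\infty)\|_6\le C\kappa^{1/2}.
\]
By Corollary \ref{cor:dyadic}, $|I_\kappa-I_{\kappa'}|\le C((\e/\kappa)^{1/2}+\kappa)$ for $\kappa/2\le\kappa'\le\kappa$. Summing over the dyadic scales between $\e/\ell$ and $\kappa$ gives $|I_\kappa-I_{\e/\ell}|\le C(\ell^{1/2}+\kappa)$. We let $\e\to0$ and then $\kappa\to0$, and obtain
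\begin{equation}\label{limI}
\limsup_{\e\to0}|I_{\e/\ell}-u(\infty)|\le C\ell^{1/2}.
\end{equation}

For small $\ell$, the function $x\mapsto\ov{\psi(\e x)}(a_x^{\e/\ell})^2\Psi$ has Fourier support in $|p|\le8\e/\ell$. So we may replace $a_x\Psi'$ by $a_x^{8\e/\ell}\Psi'$ in $I_{\e/\ell}$. Since $a_x^{\e/\ell}=\e\beta(\chi_{\ell,\e x})$, the result is a Riemann sum for the integral in the statement. The scalar product in that integral is bounded and Lipschitz in $\sx$, uniformly in $\e$, by Lemma \ref{lm:beta} i). The claim now follows from \eqref{limR} and \eqref{limI}.
\end{proof}

\begin{theorem}\label{thm:conv}
Every limit point in Theorem \ref{thm:comp} solves \eqref{hier}.
\end{theorem}

\begin{proof}
We differentiate $\la\bpsi,\gamma^{(k)}_{\e,s}\bpsi'\ra$ in $s$, using \eqref{motion}, and integrate from $0$ to $t$. The kinetic terms converge. By parts ii) and iv) of Lemma \ref{lm:beta}, Proposition \ref{prop:repl} applies to
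\[
\Big\la\beta(\bpsi')\Phi_s,R(\psi_j)\prod_{i\ne j}\beta(\psi_i)\Phi_s\Big\ra .
\]
Write $\gamma_s^{(k+1)}=\sum_l|v_l\ra\la v_l|$. Let $v_l'(\sx)$ be obtained by testing $v_l$ against $\bpsi'$ in the first $k$ variables. Let $v_l''(\sx,\sx')$ be obtained by testing $v_l$ against the $\psi_i$ with $i\ne j$. Up to an error $C\ell^{1/2}$, every limit point of the term above equals
\[
g\sum_l\int d\sx\;\ov{\psi_j(\sx)}\;\ov{(\chi(\ell p/8)v_l')(\sx)}\;\big(\chi(\ell p_1)\chi(\ell p_2)v_l''\big)(\sx,\sx).
\]
We have the trace inequality $\int|v(\sx,\sx)|^2d\sx\le C\|S_1S_2v\|^2$ (see \cite[Lemma 6.4]{ESY}). By this inequality, \eqref{apriori} and dominated convergence, the last expression tends, as $\ell\to0$, to
\[
g\big\la\bpsi,\tr_{k+1}\big(\delta(\sx_j-\sx_{k+1})\gamma_s^{(k+1)}\big)\bpsi'\big\ra .
\]
The terms with $R(\psi_j')$ give the other half of the commutator. All terms are bounded uniformly in $s$, so we can pass to the limit under the time integral. Finally, $\cD$ is invariant under the free evolution. The same computation with freely evolving test functions removes the kinetic terms and gives \eqref{hier}.
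\end{proof}

\section{Proof of Proposition \ref{prop:nf}}

\emph{Commutators.} Let $\|\cdot\|'_\rho$ be defined like $\|\cdot\|_\rho$, with an extra factor $|A\cup B|$. Then $\|X\|'_{\rho-\sigma}\le\|X\|_\rho/(e\sigma)$ for $\sigma>0$.

On one site, the product of two monomials is zero or a monomial. The only exception is $|0\ra\la j|j\ra\la0|=1-\sum_{i\geq1}|i\ra\la i|$. Hence a product of two monomials whose supports share $k\ge1$ sites is a sum of at most $(d+1)^k$ monomials with coefficients $\pm1$. For each of these, $w$ is at most the sum of the two original values minus $k$. Monomials with disjoint supports commute. As $d+1\le e^d$, we obtain for $\rho\ge d$
\begin{equation}\label{c1}
\|[G,X]\|_\rho\le2\|G\|'_\rho\|X\|_\rho+2\|G\|_\rho\|X\|'_\rho .
\end{equation}
Constant terms of interactions are discarded throughout, since they do not affect the dynamics. Applying \eqref{c1} $k$ times, with a loss $\sigma/k$ each time, gives
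\begin{equation}\label{c2}
\|\ad_G^kX\|_{\rho-\sigma}\le k!\,\big(4\|G\|_\rho/\sigma\big)^k\|X\|_\rho,\qquad \rho-\sigma\ge d .
\end{equation}
The same bound holds with an operator $O$ in place of $X$, in the norms $|\cdot|_\rho$.

\medskip

\emph{The homological equation.} Let $Y$ be a self-adjoint interaction without good monomials. Define
\[
G(A,B)=\frac{Y(A,B)}{E(A)-E(B)} .
\]
Then $G^*=-G$ and $[G,\Hon]=-Y$. For the monomials in question, $E(A)\ne E(B)$ and $\min(E(A),E(B))\le n$. The possible values of $E(A)$ form a locally finite set, so $|E(A)-E(B)|$ is bounded below. Moreover,
\[
|A\cup B|\le C_n\big(E(A)+E(B)\big)\le C_n\big(|E(A)-E(B)|+2n\big).
\]
Therefore
\begin{equation}\label{gain}
\|G\|'_\rho\le C_n\|Y\|_\rho .
\end{equation}
This gain of a factor $|A\cup B|$ is what makes the iteration converge. It is the reason why the terms with $E(A),E(B)>n$ are left in place.

\medskip

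\emph{The iteration.} Put $\rho_j=d+2^{-j}$, $C_V=\|V\|'_{\rho_0}$, $X_0=\lambda\bar V$ and $Y_0=\lambda(V-\bar V)$. Suppose that $H_j=\Hon+X_j+Y_j$, where $X_j$ is good, $Y_j$ has no good monomials, and
\begin{equation}\label{ind}
\|X_j\|'_{\rho_j}\le2C_V\lambda,\qquad \|Y_j\|_{\rho_j}\le C_V\lambda\,8^{-j}.
\end{equation}
Let $G_j$ be associated with $Y_j$ as above. Then $H_{j+1}:=e^{\ad_{G_j}}H_j=\Hon+X_j+Q_j$, with
\[
Q_j=[G_j,X_j]+\sum_{k\ge2}\frac{\ad_{G_j}^kX_j}{k!}+\sum_{k\ge1}\frac{k\,\ad_{G_j}^kY_j}{(k+1)!}.
\]
We bound the first term by \eqref{c1} and \eqref{gain}, and the two series by \eqref{c2} with $\sigma=2^{-j-2}$. For small $\lambda$ this gives
\[
\|Q_j\|_{\rho_j-2^{-j-2}}\le C_n\lambda^28^{-j},\qquad \|Q_j\|'_{\rho_{j+1}}\le C_n\lambda^24^{-j}.
\]
Add the good part of $Q_j$ to $X_j$ to form $X_{j+1}$, and call the rest $Y_{j+1}$. Then \eqref{ind} holds for all $j$ if $\lambda\le\lambda_0(n)$. The $X_j$ converge in $\|\cdot\|_d$ to an interaction $X$ satisfying i). Every step respects the lattice symmetries.

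\medskip

\emph{The automorphism.} A self-adjoint interaction with finite norm $\|\cdot\|_d$ generates a group of automorphisms, and the local observables are a core for its generator \cite[Theorem 6.2.4]{BR}. Let $\alpha_j=e^{\ad_{G_j}}$. By \eqref{c2},
\[
|\alpha_j^{\pm1}(O)-O|_{\rho_{j+1}}\le C_n\lambda4^{-j}|O|_{\rho_j}.
\]
Hence $\alpha_j\cdots\alpha_0(O)$ converges in $|\cdot|_d$ for local $O$, and the limit $\alpha(O)$ satisfies ii). The inverses $\alpha_0^{-1}\cdots\alpha_j^{-1}(O)$ converge in operator norm, because automorphisms are isometric. So $\alpha$ is an automorphism.

The Jacobi identity gives $\alpha_j([H_j,O])=[H_{j+1},\alpha_j(O)]$ for local $O$, all series being absolutely convergent. By the core property, $\alpha_j$ intertwines the dynamics of $H_j$ and $H_{j+1}$. By the Trotter-Kato theorem, $\alpha$ intertwines the dynamics of \eqref{ham} and of $\Hon+X$.

\medskip

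\emph{The ground state.} Good monomials have $A,B\ne\emptyset$. Applying \eqref{dual} in each sector of fixed particle number, we get $\|X\Psi\|\le C_n\lambda\|\Hon\Psi\|$. So $H=\Hon+X$ is self-adjoint and non-negative on $\cF$, it annihilates the empty configuration $\Omega$, and the vectors $O\Omega$ with local $O$ form a core. Since $HO\Omega=[\Hon+X,O]\Omega$, the state defined by $\Omega$ is invariant, and $H$ is its GNS Hamiltonian. Thus $\la\Omega,\alpha(\cdot)\Omega\ra$ is a ground state of \eqref{ham}, and it equals $\omega$ by uniqueness. This proves iii). \hfill$\Box$

\appendix

\section{The Coherent Initial Data}

\begin{lemma}\label{lm:coh}
The states \eqref{coh} differ by $o(1)$ in norm from states satisfying the hypotheses of Theorem \ref{thm:2}.
\end{lemma}

\begin{proof}
Let $z_x=\e\ph(\e x)$. Denote the exponent in \eqref{coh} by $\mathcal A$, and put $\mathcal A^\circ=\sum_x(z_xa_x^*-\ov{z_x}a_x)$. For $0\le t\le1$, the vector $\Psi^\circ_t=e^{t\mathcal A^\circ}\Omega\in\Fp$ is a product state. In $\Psi_1^\circ$, the operator $a_x$ has mean $z_x+O(|z_x|^3)$, depending smoothly on $z_x$, and variance $\sin^4|z_x|$. It follows that $\la\Psi_1^\circ,T\Psi_1^\circ\ra\le C\e$, and that \eqref{eig} holds for $\psi\in\cD$. Also, $\e\cN$ concentrates at $\|\ph\|_2^2$.

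Project onto $\cN\le(\|\ph\|_2^2+1)/\e$ and normalize. This changes the vector by $o(1)$ and preserves the energy bound. It also preserves \eqref{eig}, since $\beta(\psi)$ lowers $\cN$ by one. By Lemma \ref{lm:beta} i), \eqref{eig} then extends to all $\psi\in L^2$. By Duhamel's formula, it remains to show that
\[
\|(\mathcal A-\mathcal A^\circ)\Psi_t^\circ\|\le C\e^{1/2},\qquad 0\le t\le1 .
\]

Write $c_x=\sum_y\ov{s(y-x)}a_y+q_x$. Since $s$ is even and has sum one, $\|s*z-z\|_2\le C\e^{3/2}$. The linear terms therefore contribute $O(\e)$.

By \eqref{cvac}, $q_x\Omega=q_x^*\Omega=0$. Moreover, $q_x$ has no matrix elements within $\cF_1$, because $c_x$ changes the energy by at least $1-\delta$. By the Lieb-Robinson bound (see \cite{BDN}) and Proposition \ref{prop:nf}, $q_x$ is approximated by operators in the cube of radius $r$ around $x$, with an error decaying faster than any power of $r$.

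Take the partial expectation of $q_x$ in the vacuum outside this cube. The resulting operator again has the three vanishing properties just listed. Taking differences in $r$, we write $q_x=\sum_{r\ge1}q_{x,r}$. Each $q_{x,r}$ is supported in the cube of radius $r$ and has the three properties, and $b_r=\|q_{x,r}\|$ decays faster than any power.

In $\Psi_t^\circ$, the components with at least one and with at least two particles in the cube have norms at most $Cr^{3/2}\e$ and $Cr^3\e^2$. Hence
\[
\|q_{x,r}\Psi_t^\circ\|\le Cb_rr^{3/2}\e,\qquad |\la\Psi_t^\circ,q_{x,r}\Psi_t^\circ\ra|\le Cb_rr^{9/2}\e^3 .
\]
Operators in disjoint cubes are uncorrelated. So $\sum_x\ov{z_x}q_{x,r}$ has mean at most $Cb_rr^{9/2}\e$ and variance at most $Cb_r^2r^6\e$. The same holds for its adjoint. Summing over $r$ completes the proof.
\end{proof}

\section{Local Observables}

\begin{lemma}\label{lm:obs}
For normalized $\Psi\in\cL_\Lambda$,
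\[
\big\|\big(M_\e(f)-F_O\beta(f)-\ov{F_O}\beta(f)^*\big)\Psi\big\|\le C\e^{1/2}.
\]
\end{lemma}

\begin{proof}
We expand $\alpha(O)$ in monomials. The constant term is $\omega(O)$. The pure linear terms are $\sum_y(o(y)a_y+\ov{o(y)}a_y^*)$, and $\sum_yo(y)=F_O$ by \eqref{cvac}. Since $f$ is smooth, their contribution to $M_\e(f)\Psi$ is $(F_O\beta(f)+\ov{F_O}\beta(f)^*)\Psi+O(\e)$. The terms $a_y^*a_z$ contribute $O(\e)$ by \eqref{dual}.

In each remaining monomial $a_A^*a_B$, one of $A$ and $B$ has at least two points or is not pure. Call it $Y$, and let $w=w(A\cup B)$. Then $\sum_x\|a_{Y+x}\Psi\|^2\le Cw^2\e$. If the translates of $A\cup B$ by $x$ and $x'$ are disjoint, commuting the two monomials gives
\[
|\la a_{A+x'}^*a_{B+x'}\Psi,a_{A+x}^*a_{B+x}\Psi\ra|\le\|a_{Y+x}\Psi\|\,\|a_{Y+x'}\Psi\| .
\]
For each $x$ there are at most $w^2$ other values of $x'$. Therefore
\[
\Big\|\e^2\sum_xf(\e x)a_{A+x}^*a_{B+x}\Psi\Big\|^2\le Cw^2\e^4\sum_xf(\e x)^2\le Cw^2\e .
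\]
These bounds can be summed over $A$ and $B$, because $|\alpha(O)|_d<\infty$.
\end{proof}

\end{document}
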